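# A threshold hypersurface in energy space for supercritical NLS in 1D

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the mass supercritical pure power NLS on the line we classify all $H^1$ solutions whose mass and energy lie below or slightly above those of the ground states. No symmetry or spatial decay is assumed. Each such solution scatters, blows up in finite time, or converges to a moving ground state plus radiation. The solutions of the last kind fill a $C^1$ hypersurface, with scattering on one side and blow up on the other.

## §1 Introduction

We study the Cauchy problem
$$iu_t+u_{xx}+F(u)=0,\quad F(u)=|u|^{p-1}u,\quad u(0)=u_0\in H^1(\mathbb R,\mathbb C),\quad 5<p<\infty. \tag{1.1}$$
Let $T_+$ be the forward lifespan of $u$. The symmetries of (1.1) are the translations, the phase rotations and the maps
$$u\mapsto \lambda^{\frac2{p-1}}e^{i(cx-c^2t)}u(\lambda^2t,\lambda(x-2ct)),\qquad\lambda>0,\ c\in\mathbb R.\tag{1.2}$$
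The flow conserves
$$M=\tfrac12\|u\|_2^2,\qquad P=\tfrac12\operatorname{Im}\int\bar uu_x,\qquad E=\tfrac12\|u_x\|_2^2-\tfrac1{p+1}\|u\|_{p+1}^{p+1}.$$
Put $\phi(x)=(\frac{p+1}2)^{\frac1{p-1}}\operatorname{sech}^{\frac2{p-1}}(\frac{p-1}2x)$ and $\phi_\omega(x)=\omega^{\frac1{p-1}}\phi(\sqrt\omega x)$. The ground states form the set
$$G=\{e^{i\vartheta+iv(x-y)}\phi_\omega(x-y):\ \omega>0,\ \ \vartheta,v,y\in\mathbb R\}.$$
With $\sigma=\frac{p+3}{p-5}$, an open invariant neighborhood of $G$ is
$$\mathcal H=\{u\in H^1\setminus\{0\}:\ M^\sigma(E-P^2/M)<M(\phi)^\sigma(E(\phi)+\epsilon_0^2)\}.$$
Solutions close to $G$ will be written as
$$u(t,x)=e^{i\vartheta(t)+iv(t)(x-y(t))}\phi_{\omega(t)}(x-y(t))+R(t,x).\tag{1.3}$$

**Theorem 1.1.** *There is $\epsilon_0=\epsilon_0(p)>0$ such that $\mathcal H$ is the disjoint union of three sets $S,X,B$, invariant under the flow and the symmetries, with the following properties.*

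- *If $u_0\in S$, then $T_+=\infty$ and $e^{-it\partial_x^2}u(t)$ converges in $H^1$ as $t\to+\infty$.*

- *If $u_0\in B$, then $T_+<\infty$.*

- *$X$ is a $C^1$ hypersurface containing $G$. Each point of $X$ has a neighborhood $U\subset\mathcal H$ and a function $\Theta\in C^1(U,\mathbb R)$ without critical points such that*
$$S\cap U=\{\Theta<0\},\qquad X\cap U=\{\Theta=0\},\qquad B\cap U=\{\Theta>0\}.$$

- *If $u_0\in X$, then $T_+=\infty$ and (1.3) holds on some interval $[t_0,\infty)$, with $C^1$ parameters and*
$$\mathcal N:=\|R\|_{L^\infty_tH^1_x\cap L^6_tL^\infty_x}+\|\langle x-y\rangle^{-2}R\|_{L^2_tH^1_x}+\|(\dot\omega,\dot v,\dot y-2v,\dot\vartheta-\omega-v^2)\|_{L^1_t}^{1/2}<\infty.\tag{1}$$
*There are $\omega_\infty>0$, $v_\infty\in\mathbb R$ and $r_\infty\in H^1$ such that, as $t\to+\infty$,*
$$(\omega,v)\to(\omega_\infty,v_\infty),\qquad\|R(t)\|_\infty\to0,\tag{2}$$
$$\|(\partial_x-iv_\infty)(R(t)-e^{it\partial_x^2}r_\infty)\|_2\to0.\tag{3}$$

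- *If $u_0\in X$ is even, then $y=v=0$, the norm $\|R\|_{L^4_tL^\infty_x}$ can be added to $\mathcal N$, and*
$$\|R(t)-e^{it\partial_x^2}r_\infty\|_{H^1}\to0.\tag{4}$$

- *For each $g_0\in G$ there is $C$ with this property. If $u_0\in X$ and $\epsilon=\|u_0-g_0\|_{H^1}\le1/C$, then we can take $t_0=0$, we have $\mathcal N\le C\epsilon$, and the initial parameters are within $C\epsilon$ of those of $g_0$.*

*Remark.* The conjugate sets $\bar S,\bar X,\bar B$ describe negative times. We show in §5 that all nine combinations of past and future behavior occur arbitrarily close to $\phi$, and that the even elements of $X$ form a $C^1$ hypersurface in the space of even functions.

*Remark.* For data that are not even we prove (3) but not (4). We do not exclude that some mass travels at the limiting velocity of the ground state and flattens out without becoming a free wave.

Theorem 1.1 strengthens the main theorem of Cuccagna [C]. That paper treats even data near $G$. It finds an invariant set of solutions converging to ground states, which locally contains the graph of a possibly discontinuous function. It asks whether this set is a continuous hypersurface, and what happens to the data outside it. We answer both questions and remove the symmetry. Earlier, Krieger & Schlag [KS] had constructed a Lipschitz hypersurface in a weighted space. See Chen & Moutinho [ChM] for multi-solitons and Beceanu [B] for the cubic NLS in $\mathbb R^3$.

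The model for our classification is the work of Nakanishi & Schlag [NS1] on radial solutions of the cubic NLS in $\mathbb R^3$, and the idea of a one-pass theorem (Proposition 4.2) is theirs. Their proof needs the radial Sobolev inequality, which gives no decay on the line. The one dimensional result [KNS] concerns the Klein–Gordon equation, where the speed of propagation is finite. For (1.1), see [FXC, Gu, AN] below the ground state threshold, [CFR] at the threshold, and [DR] for certain data of finite variance above it.

Recently Yang [Y] and Liu & Yang [LY] proved finite time blow up below the threshold, in dimensions at least 2, without symmetry or finite variance. In §3 we use their virial multiplier. We add the observation that its error term can be localized to the region of low density. The multiplier then works arbitrarily close to $G$ and yields a one-pass theorem. We know of no earlier one-pass theorem for a pure power NLS that covers general $H^1$ data.

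The hypersurface is obtained with invariant cones, as in [BJ, NS2]. Local decay of $R$ follows the scheme of Cuccagna & Maeda [CM], which combines a virial inequality of Kowalczyk, Martel & Muñoz [KMM] with Kato smoothing. To pass from local decay to (3) we need no Strichartz estimates for a moving potential. We use instead the bilinear identity of Planchon & Vega [PV] and an averaging argument in frequency.

We write $\langle f,g\rangle=\operatorname{Re}\int f\bar g$, $\langle x\rangle=(1+x^2)^{1/2}$ and $D=-i\partial_x$. The norms of $H^1$ and $L^q$ are $\|\cdot\|$ and $\|\cdot\|_q$. The uncentered maximal operator in $x$ is $\mathcal M$. We fix an even $\chi\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. For the local theory and the Strichartz estimates see [Ca]. Since $H^1$ is an algebra and $F\in C^3$, the flow is $C^1$ in the data.

## §2 Linearization and modulation

Let
$$L_\omega w=-w''+\omega w-p\phi_\omega^{p-1}\operatorname{Re}w-i\phi_\omega^{p-1}\operatorname{Im}w,\qquad L=L_1,\qquad\mathcal L=-iL.$$
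The linearization of (1.1) at $e^{it}\phi$ is $w_t=\mathcal Lw$. For the vector $k=(w,\bar w)$ it reads $ik_t=Hk$, where $H=\operatorname{diag}(1,-1)(1-\partial_x^2)+V$ and $|V(x)|\lesssim e^{-4|x|}$. We write $\partial_\omega\phi$ for the derivative at $\omega=1$. The next result is known, see [W2] and [KS, §9].

**Theorem 2.1.**

1. *$L$ has exactly one negative eigenvalue, which is simple. Its kernel is spanned by $i\phi,\phi'$ and its essential spectrum is $[1,\infty)$. It is nonnegative on purely imaginary functions.*
2. *The generalized kernel of $\mathcal L$ is spanned by $i\phi,\phi',\partial_\omega\phi,ix\phi$, with $\mathcal L\partial_\omega\phi=i\phi$ and $\mathcal L(ix\phi)=-2\phi'$. There are $\mu>0$ and nonzero even Schwartz functions $\xi_+$ and $\xi_-=\overline{\xi_+}$ with $\mathcal L\xi_\pm=\pm\mu\xi_\pm$.*
3. *The only real eigenvalue of $H$ is $0$, and $Hk=\pm k$ has no nonzero bounded solution.*

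Let $\Omega(f,g)=\langle if,g\rangle$, so that $\Omega(\mathcal Lf,g)=\langle Lf,g\rangle$. Then $\langle L\xi_+,\xi_+\rangle=0$. Since $i\operatorname{Im}\xi_+\notin\ker L$, the form $L$ is negative on $\operatorname{Re}\xi_+$, and $\Omega(\xi_+,\xi_-)\ne0$. Also $\langle\phi,\partial_\omega\phi\rangle\neq0$. So $\Omega$ is nondegenerate on the span of the six functions above, and there is an $\mathcal L$ invariant decomposition
$$w=z_+\xi_++z_-\xi_-+a_1i\phi+a_2\phi'+b_1\partial_\omega\phi+b_2ix\phi+w_c,\tag{2.1}$$
with $w_c$ $\Omega$-orthogonal to that span. The coefficients $a_1,a_2,b_1,b_2$ are nonzero multiples of $\langle w,i\partial_\omega\phi\rangle$, $\langle w,x\phi\rangle$, $\langle w,\phi\rangle$, $\langle w,i\phi'\rangle$ respectively.

**Lemma 2.2.** *We have $\langle Lw_c,w_c\rangle\sim\|w_c\|^2$. If $a(w)=0$, then $\|w\|^2\lesssim\langle Lw,w\rangle+C\langle w,\phi^p\rangle^2$.*

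*Proof.* Suppose $\langle Lf,f\rangle<0$. By Theorem 2.1(1), $L$ is nonnegative on $\{Lf\}^\perp$, and its null vectors there lie in $\ker L$. As $\ker L\cap\{a=0\}=0$ and the essential spectrum is positive, $L$ is coercive on $\{Lf\}^\perp\cap\{a=0\}$. Take first $f=\operatorname{Re}\xi_+$, and then $f=\phi$, for which $Lf=-(p-1)\phi^p$. ∎

In particular $\langle\xi_+,\phi^p\rangle\ne0$. We choose $\xi_+$ so that this number is positive.

Set $d(u)=\inf_{\vartheta,y}\|u-e^{i\vartheta}\phi(\cdot-y)\|$. When $d(u)$ is small, the implicit function theorem gives
$$u=e^{i\vartheta}(\phi+w)(\cdot-y),\qquad a(w)=0,\qquad\|w\|\sim d(u).\tag{2.2}$$
Along a solution the parameters are $C^1$, and
$$w_t=\mathcal Lw-i(\dot\vartheta-1)(\phi+w)+\dot y(\phi+w)_x+i\big(F(\phi+w)-F(\phi)-F'(\phi)w\big).\tag{2.3}$$
Applying the functionals $a$ and $z_\pm$ we get
$$|\dot\vartheta-1|+|\dot y|\lesssim d,\qquad\dot z_\pm=\pm\mu z_\pm+O(d^2).\tag{2.4}$$

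A unique map (1.2) takes a nonzero solution $u$ to a solution $u^\sharp$ in
$$\Sigma=\{M=M(\phi),\ P=0\}.$$
On $\Sigma$ we put $e=(E-E(\phi))_+^{1/2}$, so that $\mathcal H\cap\Sigma=\{e<\epsilon_0\}$. For $u\in\Sigma$ as in (2.2), the expansions of $M$, $P$ and $E+M$ give
$$|b|\lesssim d^2,\qquad E(u)-E(\phi)=\tfrac12\langle Lw,w\rangle+O(d^3).\tag{2.5}$$
By Lemma 2.2 it follows that
$$e\lesssim d\lesssim|z_+|+|z_-|+e.\tag{2.6}$$

**Lemma 2.3.** *There are $\delta_0\in(0,1)$ and $C_0$ such that any solution in $\Sigma$ with $d(u(t))\le\delta_0$ for all $t\ge t_1$ satisfies*
$$\sup_{t\ge t_1}d(u(t))\le C_0d(u(t_1)),\qquad\limsup_{t\to\infty}d(u(t))\le C_0e.$$

*Proof.* Let $s\ge t_1$ and $d_s=\sup_{t\ge s}d(u(t))$. Integrate (2.4) from $+\infty$ for $z_+$ and from $s$ for $z_-$. By (2.6),
$$d(u(t))\lesssim e^{-\mu(t-s)}d(u(s))+d_s^2+e\qquad(t\ge s).$$
For the first claim take $s=t_1$. For the second let $t\to\infty$ and then $s\to\infty$. ∎

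The virial functional is
$$K(u)=\|u_x\|_2^2-\tfrac{p-1}{2(p+1)}\|u\|_{p+1}^{p+1}=\tfrac{p-1}2E(u)-\tfrac{p-5}4\|u_x\|_2^2.\tag{2.7}$$
We have $K(\phi)=0$ and $K'(\phi)=-2\phi-\frac{p-5}2\phi^p$. For $M(f)\le M(\phi)$, the sharp Gagliardo–Nirenberg inequality [W1] gives
$$\tfrac{p-1}{2(p+1)}\|f\|_{p+1}^{p+1}\le\|f_x\|_2^2\,\big(\|f_x\|_2/\|\phi'\|_2\big)^{\frac{p-5}2}.\tag{2.8}$$
So $K(u)<0$ implies $\|u_x\|_2>\|\phi'\|_2$ on $\Sigma$. We also recall the compactness of optimizing sequences: if $\|f_n\|_2$, $\|\partial_xf_n\|_2$ and $\|f_n\|_{p+1}$ tend to their values at $\phi$, then $d(f_n)\to0$.

**Lemma 2.4.** *There are $\epsilon_1,C_1>0$ such that $u\in\Sigma$, $e\le\epsilon_1$ and $d(u)\ge C_1e$ imply $|K(u)|\gtrsim\min(d(u),1)\|u_x\|_2^2$.*

*Proof.* For small $d$, (2.5) gives $K=-\frac{p-5}2\langle w,\phi^p\rangle+O(d^2)$. Then Lemma 2.2 gives $d\lesssim e+|K|$, which is the claim.

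For the remaining range, suppose that $u_n\in\Sigma$, $e(u_n)\to0$ and $K(u_n)=o(\|\partial_xu_n\|_2^2)$. Then $\limsup\|\partial_xu_n\|_2\le\|\phi'\|_2$ by (2.7), and $\liminf\|\partial_xu_n\|_2\ge\|\phi'\|_2$ by (2.8). So $u_n$ is an optimizing sequence and $d(u_n)\to0$. ∎

## §3 A virial estimate for negative $K$

Let $iR_t+R_{xx}+WR=\Gamma$ with $W$ real. The densities $\rho=|R|^2$ and $j=\operatorname{Im}(\bar RR_x)$ satisfy
$$\begin{aligned}\rho_t+2j_x&=\mathfrak m:=2\operatorname{Im}(\bar R\Gamma),\\ j_t+\big(2|R_x|^2-\tfrac12\rho_{xx}\big)_x&=\mathfrak p:=W_x\rho+\operatorname{Re}(\bar\Gamma R_x-\bar R\Gamma_x).\end{aligned}\tag{3.1}$$
If $W=|R|^{p-1}$, then $W_x\rho=\frac{p-1}{p+1}(|R|^{p+1})_x$. The integrated forms of (3.1) used below hold for $H^1$ solutions by mollification. In particular, if $u$ solves (1.1) and $\Psi(x)$ is bounded with $\Psi'\in H^1$, then
$$\frac d{dt}\int\Psi j=\int\Psi'\big(2|u_x|^2-\tfrac{p-1}{p+1}|u|^{p+1}\big)+\frac12\int\Psi''\rho_x.\tag{3.2}$$

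The following lemma and its proof come from [Y] and [LY, §2], except for the restriction to $\{\rho<\theta\}$ in item 3.

**Lemma 3.1.** *Let $0<\theta\le1\le\Lambda$. To each nonzero $u\in H^1$, with $\rho=|u|^2$ and $m(x)=\int_{-\infty}^x\rho$, one can associate a function $\Psi$ such that:*

1. *$0\le\Psi\le2e^\Lambda M(u)/\theta$, $\Psi'\in H^1$, $0\le\Psi'\le1$, and $\Psi'=1$ where $\rho\ge\theta$;*
2. *if $\tilde u$ is another such function and $m-\tilde m\in L^2$, then $\|\Psi-\tilde\Psi\|_2\le e^\Lambda\theta^{-1}\|m-\tilde m\|_2$ and $\langle\Psi-\tilde\Psi,m-\tilde m\rangle\ge0$;*
3. *$\int|\Psi''\rho_x|\lesssim\Lambda^{-1}\int_{\{\rho<\theta\}}|u_x|^2$.*

*Proof.* Let
$$U(x,l)=2\int_0^1(1-\tau)\rho(x+\tau l)\,d\tau,\qquad\rho^*(x)=\sup_{l\in\mathbb R}U(x,l)\ge\rho(x).$$
The function $\rho^*$ is positive and vanishes at infinity. Since $|U_x|\le2\mathcal M\rho_x$, it is locally absolutely continuous with $\rho^*_x\in L^2$.

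For $s>0$ let $q(x)=s^{-1}\int_0^xm-x^2/2$. Let $\hat q$ be its least concave majorant and $Z=\hat q-q$. We have $Z(x)=0$ exactly when the tangent to $q$ at $x$ lies above $q$. Since
$$q(x+l)-q(x)-lq'(x)=\tfrac{l^2}2\big(s^{-1}U(x,l)-1\big),$$
the set $\{Z>0\}$ is the bounded open set $\{\rho^*>s\}$. The function $\hat q$ is affine on each of its components, and $\hat q'=q'$ outside it. Hence
$$\Psi_s:=x+\hat q'=m/s+Z'$$
is Lipschitz, with $\Psi_s'=1$ on $\{\rho^*>s\}$ and $\Psi_s'=\rho/s\le1$ a.e. elsewhere. In particular $0\le\Psi_s\le2M/s$. Moreover
$$s^{-1}\langle\Psi_s-\tilde\Psi_s,m-\tilde m\rangle-\|\Psi_s-\tilde\Psi_s\|_2^2=\int(\Psi_s'-\tilde\Psi_s')(Z-\tilde Z)=\int(1-\tilde\Psi_s')Z+(1-\Psi_s')\tilde Z\ge0.$$
Define $\Psi=\Lambda^{-1}\int_{e^{-\Lambda}\theta}^\theta\Psi_s\,ds/s$. Item 2 follows from the last inequality. With $\varrho=\min(\theta,\max(\rho^*,e^{-\Lambda}\theta))$ we compute
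$$\Lambda\Psi'=\log(e^\Lambda\varrho/\theta)+\rho\,(\varrho^{-1}-\theta^{-1}).$$
This completes item 1 and shows that, a.e.,
$$\Lambda|\Psi''|\le\mathbf 1_{\{\rho^*<\theta\}}(|\rho_x|+|\rho^*_x|)/\rho^*.$$

Let $f=\mathbf 1_{\{\rho<\theta\}}|u_x|$. On $\{\rho^*<\theta\}$ we have $|\rho_x|\le2\sqrt{\rho^*}f$. We claim that also $|\rho_x^*|\le4\sqrt{\rho^*}\mathcal Mf$ a.e. on this set. Where $\rho^*=\rho$ the two derivatives agree a.e. At a point of differentiability with $\rho<\rho^*<\theta$, the supremum is attained at some $l\ne0$. There $U_l=0$ and $\rho^*_x=U_x$. The identity $U_x-U_l=2(U-\rho)/l$ then gives
$$|\rho_x^*|\le4\sqrt{\rho^*}\,\big(\sqrt{\rho^*}-|u(x)|\big)/|l|.$$
Between $x$ and $x+l$ the function $|u|$ reaches the value $\sqrt{\rho^*(x)}<\sqrt\theta$. Integrating up to the first such point, we get $\sqrt{\rho^*(x)}-|u(x)|\le|\int_x^{x+l}f|$. This proves the claim. Thus $\Lambda|\Psi''\rho_x|\lesssim f\mathcal Mf$, and item 3 follows. ∎

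**Lemma 3.2.** *Let $u$ be a solution in $\Sigma$ with $e\le\epsilon_1$, and let $0<\delta\le1$ with $\delta\ge C_1e$. Suppose that $K(u)<0$ and $d(u)\ge\delta$ on an interval $I$. Then $|I|\le C(\delta)$. If $I$ is compact and $d(u)=\delta$ at both endpoints, then*
$$\int_I\min(d(u(t)),1)\,dt\lesssim\delta.$$

*Proof.* Let $\Psi(t)$ be associated to $u(t)$, and let $J(t)=\int\Psi(t)j(t)$. Since $m_t=-2j\in C_tL^2_x$, as $s\downarrow0$ we have in $L^2$
$$m(t+s)-m(t)=-2s\,j(t+s)+o(s),\qquad\Psi(t+s)-\Psi(t)=O(s).$$
By Lemma 3.1(2), $J$ is continuous and $\int(\Psi(t+s)-\Psi(t))j(t+s)\le o(s)$. So at every $t$ the upper right Dini derivative $\partial^+J$ is bounded by the right side of (3.2). By Lemma 3.1,
$$\partial^+J\le2K(u)+C\theta+C\Lambda^{-1}\int_{\{\rho<\theta\}}|u_x|^2.$$

If $d\le1$, write $u=\phi+w$ up to phase and translation, with $\|w\|\lesssim d$. On $\{\rho<\theta\}$ we have $\phi\le\sqrt\theta+Cd$. Since $|\phi'|\le\phi\sim e^{-|x|}$, the last integral is $O(\theta+d^2)$. For all values of $d$ it is therefore $O(\theta+\min(d,1)\|u_x\|_2^2)$. Fix $\Lambda$ large and $\theta=c\delta$ with $c$ small, where $\Lambda$ and $c$ depend only on $p$. Lemma 2.4 gives
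$$\partial^+J\le K(u)\le-c'\min(d,1)\|u_x\|_2^2.\tag{3.3}$$
Since $1+J^2\lesssim\delta^{-2}\|u_x\|_2^2$, we get $\partial^+\arctan J\le-c''\delta^3$. This bounds $|I|$.

At a time when $d=\delta$, write $u=e^{i\vartheta}(\phi+w)(\cdot-y)$ with $\|w\|\lesssim\delta$. Since $P=0$, we have $J=\int(\Psi-\Psi(y))j$. Here $|\Psi(x)-\Psi(y)|\lesssim\min(|x-y|,\delta^{-1})$, and $j$ is a translate of $\operatorname{Im}(\phi w_x+\bar w\phi'+\bar ww_x)$. So $|J|\lesssim\delta+\delta^{-1}\delta^2$. Now integrate (3.3). ∎

## §4 The one-pass theorem and the three sets

Let $Y(I)=L^q(I,L^{p+1})$ with $q=\frac{2(p^2-1)}{p+3}$. We use the following known results, and their time reversals. For (a)–(c) see [FXC, Gu, AN]. For (d) see [CFR, Theorems 1.1 and 1.2].

(a) A solution scatters forward if and only if $T_+=\infty$ and $\|u\|_{Y(0,\infty)}<\infty$. This holds on an open set of data, on which the norm is locally bounded. It holds, with small norm, if $\|e^{it\partial_x^2}u_0\|_{Y(0,\infty)}$ is small.

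(b) If $M^\sigma E$ and $M^\sigma\|\partial_xu_0\|_2^2$ are strictly smaller than their values at $\phi$, then $u$ scatters in both directions.

(c) A bounded sequence of data has, along a subsequence, a profile decomposition
$$u_n(0)=\sum_{k\le l}e^{it_n^k\partial_x^2}\varphi^k(\cdot-x_n^k)+w_n^l,\qquad t_n^k\equiv0\ \text{ or }\ t_n^k\to\pm\infty,$$
in which $M$, $E$ and $\|\partial_x\cdot\|_2^2$ are asymptotically additive. Let $U^k$ be the solution with $\|U^k(t_n^k)-e^{it_n^k\partial_x^2}\varphi^k\|\to0$. If every $U^k$ scatters in both directions, then for large $n$ the $u_n$ are global and bounded in $Y(\mathbb R)$.

(d) If $M=M(\phi)$, $E=E(\phi)$ and $\|\partial_xu_0\|_2<\|\phi'\|_2$, then $u$ scatters in at least one direction.

**Lemma 4.1.** *For each $\delta>0$ there are $\epsilon(\delta),C(\delta)>0$ with this property. If $u_0\in\Sigma$, $e\le\epsilon(\delta)$, $K(u_0)>0$ and $d(u_0)\ge\delta$, then $u$ exists on at least one of the half lines $I=\mathbb R_\pm$ and satisfies $\|u\|_{Y(I)}\le C(\delta)$ there.*

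*Proof.* Take counterexamples $u_n$ with $e\le1/n$ and constant $n$, and apply (c). By (2.7), $\limsup\|\partial_xu_n(0)\|_2\le\|\phi'\|_2$. By (2.8), every term $f$ of the decomposition has $E(f)\gtrsim\|f_x\|_2^2$ for large $n$. Hence $M(U^k)\le M(\phi)$ and $E(U^k)\le E(\phi)$.

If one of these two inequalities is strict, (b) applies to $U^k$. Here we use that, by (2.8), $\|U^k_x\|_2$ stays away from $\|\phi'\|_2$ when $E(U^k)<E(\phi)$. So by (c) both are equalities for some $k$. Then
$$u_n(0)=e^{it_n^k\partial_x^2}\varphi^k(\cdot-x_n^k)+o(1)\quad\text{in }H^1.$$
If $t_n^k\to\pm\infty$, the free evolution of $u_n(0)$ tends to $0$ in $Y(\mathbb R_\pm)$, and (a) gives a contradiction. If $t_n^k\equiv0$, then $d(\varphi^k)\ge\delta$, which forces $\|\varphi^k_x\|_2<\|\phi'\|_2$. Now (d) and (a) give a contradiction. ∎

**Proposition 4.2 (One pass).** *For each $\delta>0$ there is $\delta'=\delta'(\delta)\in(0,\delta)$ such that any solution in $\Sigma$ with $d(u(t_1)),d(u(t_2))\le\delta'$ satisfies $d(u)<\delta$ on $[t_1,t_2]$.*

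*Proof.* We may assume that $\delta$ is small. Suppose $d(u(t_*))=\delta$ with $t_1<t_*<t_2$. By (2.6), $e\lesssim\delta'$. Take $\delta''=C\delta'\ge\max(\delta',C_1e)$. Let $(s_1,s_2)\subset[t_1,t_2]$ be the maximal interval around $t_*$ on which $d>\delta''$. By Lemma 2.4, $K(u)$ has a fixed sign on $[s_1,s_2]$.

Suppose $K>0$. If $\delta'$ is small, continuous dependence at $e^{it}\phi$ shows that $u$ stays close to the ground states for a long time before $t_1$ and after $t_2$. So its $Y$ norm exceeds $C(\delta)$ on both sides of $t_*$. This contradicts Lemma 4.1.

Suppose $K<0$. By Lipschitz dependence at $e^{it}\phi$ over unit times, $d(u(t))\ge c\delta$ whenever $|t-t_*|\le1$. If $\delta''<c\delta$, it follows that $s_2>t_*+1$, and Lemma 3.2 gives $\delta\lesssim\delta''$. This is false for small $\delta'$. ∎

Let $\delta_1=\delta'(\delta_0)$. Take $\epsilon_0\le\min(\epsilon_1,\epsilon(\delta_1))$ with $(C_0+C_1)\epsilon_0<\delta_1$. Inside $\mathcal H$ we define $S$ by forward scattering and $B$ by $T_+<\infty$. We define $X$ by the conditions $T_+=\infty$ and $d(u^\sharp(t))\le\delta_0$ for all large $t$. These sets are disjoint and invariant, and $G\subset X$.

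**Proposition 4.3.** *We have $\mathcal H=S\cup X\cup B$. If $u_0\in\mathcal H\setminus X$, then near the end of the lifespan $d(u^\sharp)>\delta_1$ and $K(u^\sharp)$ has a fixed sign. This sign is positive on $S$ and negative on $B$.*

*Proof.* Let $u=u^\sharp$. If $d(u(t_n))\le\delta_1$ along a sequence $t_n\uparrow T_+$, then $d<\delta_0$ on $[t_1,T_+)$ by Proposition 4.2. So $T_+=\infty$ and $u_0\in X$.

Otherwise $d>\delta_1$ on some $[t_1,T_+)$, where $K$ has a fixed sign by Lemma 2.4. If $K<0$, Lemma 3.2 gives $T_+<\infty$. If $K>0$, then $u$ is bounded in $H^1$ by (2.7), so $T_+=\infty$. If $\|u\|_{Y(t_1,\infty)}$ were infinite, Lemma 4.1 would fail at any $t$ with $\|u\|_{Y(t_1,t)}>C(\delta_1)$. So $u$ scatters. ∎

**Lemma 4.4.**

1. *If $u_0\in X$ is close to $\phi$, then $d(u(t))\lesssim\|u_0-\phi\|$ for all $t\ge0$.*
2. *Given $\delta>0$, the following holds for $u_0$ close enough to $\phi$. If $K(u(t))>\delta$ for some $t\ge0$, then $u_0\in S$. If $K(u(t))<-\delta$ for some $t\ge0$, then $u_0\in B$.*
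3. *$S$ and $B$ meet some neighborhood of $\phi$ in open sets.*

*Proof.* Let $\epsilon=\|u_0-\phi\|$. The parameters of $u\mapsto u^\sharp$ satisfy $|\lambda-1|+|c|\lesssim\epsilon$. At corresponding times,
$$d(u^\sharp)+\epsilon\sim d(u)+\epsilon,\qquad K(u^\sharp)=\lambda^{\frac{p+3}{p-1}}\big(K(u)-2P^2/M\big),\qquad e(u^\sharp)\lesssim\epsilon.$$

In case 1, $d(u^\sharp)\le\delta_1$ at $t=0$ and, by Lemma 2.3, for all large $t$. So $d(u^\sharp)<\delta_0$ for all $t\ge0$, and Lemma 2.3 gives the bound.

In case 2 we may take $\delta\le1$, and then $d(u^\sharp)\ge c\delta$ at the time in question. For small $\epsilon$, Proposition 4.2 gives $d(u^\sharp)>\delta'(c\delta)>(C_0+C_1)e$ at all later times. So $u_0\notin X$ and $K(u^\sharp)$ keeps its sign. We conclude by Proposition 4.3.

For item 3, note that $\|u^\sharp_x\|_2^2\ge2E(u^\sharp)\gtrsim1$. If $u_0\notin X$, Proposition 4.3 and Lemma 2.4 give $|K(u)|\gtrsim\delta_1$ at late times. Now use item 2 and continuous dependence. ∎

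## §5 Construction of the hypersurface

For $h\in H^1$ decomposed as in (2.1), set
$$n(h)^2=z_-^2+(\mu/8)^2|a|^2+|b|^2+\langle Lh_c,h_c\rangle,\qquad\mathcal C=\{h:\ n(h)<\kappa|z_+(h)|\}.$$
Then $\|h\|\sim|z_+|+n$. Since $\langle K'(\phi),\xi_+\rangle<0$, we can fix $\kappa\in(0,1)$ so small that
$$-\operatorname{sgn}(z_+(h))\,\langle K'(\phi),h\rangle\gtrsim\|h\|\qquad\text{on }\mathcal C.\tag{5.1}$$
Let $u$ be a solution written as in (2.2), and let $\tilde u$ be a second solution. We use the parameters of $u$ for both, and define $h$ by
$$\tilde u=e^{i\vartheta}(\phi+w+h)(\cdot-y).$$

**Lemma 5.1.** *Let $\delta_2$ be small. As long as $d(u)\le\delta_2$ and $\|h\|\le\delta_2$, the function $h$ cannot leave $\mathcal C$. Inside $\mathcal C$ we have $\frac d{dt}z_+^2\ge\mu z_+^2$. Outside $\mathcal C$ we have $\frac d{dt}n^2\le\frac\mu2n^2$.*

*Proof.* By (2.3),
$$h_t=\mathcal Lh-i(\dot\vartheta-1)h+\dot yh_x+O_{H^1}(\delta_2\|h\|).$$
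Under the flow of $\mathcal L$ alone, $b$ and $\langle Lh_c,h_c\rangle$ are constant, $z_-^2$ decreases and $|\dot a|\le2|b|$. So this term contributes at most $\frac\mu4n^2$ to $\frac d{dt}n^2$.

The form $n^2$ is the sum of $\|h\|_2^2+\|h_x\|_2^2$, a potential term and a finite rank form with Schwartz coefficients. The first part is invariant under phase rotations and translations. So, by (2.4), the terms with $\dot\vartheta-1$ and $\dot y$ contribute $O(\delta_2\|h\|^2)$, with no loss of derivatives. Thus
$$\tfrac d{dt}n^2\le\tfrac\mu4n^2+C\delta_2(z_+^2+n^2),\qquad\tfrac d{dt}z_+^2\ge2\mu z_+^2-C\delta_2(z_+^2+n^2).$$
For $\delta_2\ll\kappa^2$ these give the two stated inequalities. They also give $\frac d{dt}(\kappa^2z_+^2-n^2)\ge\mu(\kappa^2z_+^2-n^2)$, which proves the invariance of $\mathcal C$. ∎

**Lemma 5.2.** *Fix $\delta_2$ small, and let $u_0\in X$ and $\tilde u_0$ be close enough to $\phi$. Suppose that $h(t)\in\mathcal C$ and $\|h(t)\|\le\delta_2$ at some $t\ge0$. Then $\tilde u_0\in B$ if $z_+(h(t))>0$, and $\tilde u_0\in S$ if $z_+(h(t))<0$.*

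*Proof.* By Lemma 4.4(1), $d(u)\lesssim\|u_0-\phi\|$ at all positive times. By Lemma 5.1, $\|h\|$ reaches $\delta_2$ with $h\in\mathcal C$ and with the same sign of $z_+$. At that time
$$K(\tilde u)=\langle K'(\phi),h\rangle+O(\delta_2^2+\|u_0-\phi\|).$$
Apply (5.1) and Lemma 4.4(2). ∎

**Proposition 5.3.** *Let $\mathcal Z=\ker z_+\subset H^1$. There is a real $C^1$ function $\psi$, defined near $0$ in $\mathcal Z$, with $\psi(0)=0$ and $\psi'(0)=0$, such that for small $f\in\mathcal Z$ and $s\in\mathbb R$ the point $\phi+f+s\xi_+$ lies in $S$, $X$ or $B$ according as $s-\psi(f)$ is negative, zero or positive.*

*Proof.* Fix $C_2$ such that $f\pm C_2\epsilon\xi_+\in\mathcal C$ whenever $\|f\|<\epsilon$, and take $\epsilon$ small. Apply Lemma 5.2 with $u=e^{it}\phi$. It shows that the segment $\phi+f+s\xi_+$, $|s|\le C_2\epsilon$, has one end in $S$ and the other in $B$. By Lemma 4.4(3) and connectedness, it meets $X$ at some $s=\psi(f)$.

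Take this point as $u_0$, and any other point of the segment as $\tilde u_0$. Since $\vartheta(0)$ and $y(0)$ are small, $h(0)\in\mathcal C$. By Lemma 5.2, the points with $s>\psi(f)$ are in $B$ and those with $s<\psi(f)$ are in $S$. These sets are open near $\phi$, so $\psi$ is continuous.

To prove differentiability, fix $f_0$ and $T>0$. Let $u^0$ be the solution with datum $\phi+f_0+\psi(f_0)\xi_+$, and let $\vartheta^0,y^0$ be its parameters. Let $\Phi_T'$ be the differential of the time $T$ flow at $u^0(0)$. Define
$$\ell_T(k)=z_+\big(e^{-i\vartheta^0(T)}(\Phi_T'k)(\cdot+y^0(T))\big).$$
Lemma 5.1, applied to $u^0(0)+s\xi_+$ with $s\downarrow0$, gives $\ell_T(\xi_+)\gtrsim e^{\mu T/2}$.

Now let $u_0,\tilde u_0$ be the points of $X$ over $f,\tilde f$, and let $k=\tilde u_0-u_0$. The flow is $C^1$ and $z_+$ is a pairing with a Schwartz function. Hence
$$z_+(h(T))=\ell_T(k)+o(\|k\|)\qquad\text{as }f,\tilde f\to f_0.$$
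For such $f,\tilde f$ we have $\|h\|\le\delta_2$ on $[0,T]$, and so $h\notin\mathcal C$ there by Lemma 5.2. Lemma 5.1 gives $|z_+(h(T))|\lesssim e^{\mu T/4}\|k\|$. Put $m_T=-\ell_T|_{\mathcal Z}/\ell_T(\xi_+)$. In a neighborhood of $f_0$ depending on $T$ we obtain
$$|\psi(\tilde f)-\psi(f)-m_T(\tilde f-f)|\le Ce^{-\mu T/4}\big(\|\tilde f-f\|+|\psi(\tilde f)-\psi(f)|\big),$$
with $C$ independent of $T$.

One large value of $T$ shows that $\psi$ is Lipschitz near $f_0$. The inequality then shows that $m_T$ converges in norm as $T\to\infty$, and that the limit is a strict derivative of $\psi$ at $f_0$. A function strictly differentiable at every point is $C^1$. For $f_0=0$ we have $\ell_T=e^{\mu T}z_+$, so $m_T=0$. ∎

Near $\phi$ we take $\Theta=s-\psi(f)$. We now decrease $\epsilon_0$ so that the domain of this function contains the ball of radius $2C_0\epsilon_0$ about $\phi$. This only intersects $S,X,B$ with a smaller open invariant set. By Lemma 2.3, any point of $X$ is carried into that ball by the flow and a symmetry. Both maps are local $C^1$ diffeomorphisms preserving $S,X,B$. Pulling back $\Theta$ completes the proof of the first three items of Theorem 1.1.

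For an even point of $X$ only a phase rotation and a scaling are needed. As $\xi_+$ is even, the restriction of $\Theta$ to even functions has no critical points. Finally, the differential of $u_0\mapsto(\Theta(u_0),\Theta(\bar u_0))$ at $\phi$ is $(z_+,z_-)$, which is onto $\mathbb R^2$. So all nine pairs of signs occur near $\phi$.

## §6 Spacetime estimates for the remainder

In this section and the next, $u$ is a solution with $d(u(t))\le\delta$ for all $t\ge0$, where $\delta$ is small. By the implicit function theorem, (1.3) holds with new $C^1$ parameters and
$$R=e^{i\vartheta+iv(x-y)}r(t,x-y),\qquad r\perp\phi_\omega,\ i\phi_\omega',\ i\partial_\omega\phi_\omega,\ x\phi_\omega,\qquad\|r\|+|\omega-1|+|v|\lesssim\delta.\tag{6.1}$$
If $u$ is even, uniqueness gives $y=v=0$. Put
$$\alpha=\dot\vartheta-v\dot y+v^2-\omega,\qquad\beta=\dot y-2v,\qquad\mathcal D=\alpha+\dot vx+i\beta\partial_x.$$
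Then
$$ir_t-L_\omega r=\mathcal D(\phi_\omega+r)-i\dot\omega\partial_\omega\phi_\omega+O(|r|^2).\tag{6.2}$$
Let $\|r\|_{\rm loc}=\|e^{-|x|/8}r\|_2$. When we differentiate the orthogonality conditions, the term $L_\omega r$ drops out by Theorem 2.1(2) and scaling. Therefore
$$\nu:=|\alpha|+|\beta|+|\dot v|+|\dot\omega|\lesssim\|r\|_{\rm loc}^2.\tag{6.3}$$
The equation can also be written in the two forms
$$ir_t+r_{xx}+F(r)-(\omega+\mathcal D)r=g,\qquad iR_t+R_{xx}+WR=\Gamma,\tag{6.4}$$
where $W=|R|^{p-1}$, $\Gamma=e^{i\vartheta+iv(x-y)}g(t,x-y)$ and
$$g=\mathcal D\phi_\omega-i\dot\omega\partial_\omega\phi_\omega+F(\phi_\omega)+F(r)-F(\phi_\omega+r).$$
We have
$$|g|\lesssim e^{-|x|/2}(\nu+|r|),\qquad|g_x|\lesssim e^{-|x|/2}(\nu+|r|+|r_x|).\tag{6.5}$$

**Lemma 6.1.** *Let $\Pi$ be the spectral projection onto the generalized kernel of $H$. For all $\lambda\in\mathbb R$ and all compactly supported $k\in H^2(\mathbb R,\mathbb C^2)$,*
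$$\|k\|_{\rm loc}\lesssim\|(H-\lambda)k\|_1+\|\Pi k\|_2.$$

*Proof.* Suppose that $\|k_n\|_{\rm loc}=1$ while the right side, with $\lambda=\lambda_n$, tends to $0$. Each component $k$ of $k_n$ solves $-k''+\varkappa^2k=f$. Here $\varkappa^2=1\mp\lambda_n$, $\operatorname{Re}\varkappa\ge0$, and $\int_{|x|>l}|f|\lesssim e^{-l}+o(1)$ for $l\ge0$. Since $k$ has compact support, integration gives
$$|k'+\varkappa k|(x)\le\int_x^\infty|f|,\qquad|k'-\varkappa k|(x)\le\int_{-\infty}^x|f|.$$
So $|k'|+|\varkappa k|\lesssim1$. Hence $\lambda_n$ is bounded and $|k_n|\lesssim\langle x\rangle$. A subsequence converges locally uniformly to some $k_\infty$ with
$$\|k_\infty\|_{\rm loc}=1,\qquad Hk_\infty=\lambda k_\infty,\qquad\Pi k_\infty=0.$$
Each component of $k_\infty$ satisfies $|k'\pm\varkappa k|\lesssim e^{-|x|}$ for $\pm x>0$.

If $\varkappa>0$, the component decays exponentially. The same is true if $\varkappa$ is imaginary and nonzero, because then both square roots are allowed above. If $\varkappa=0$, the component is bounded. By Theorem 2.1(3), $\lambda=0$ and $k_\infty\in\ker H$. This contradicts $\Pi k_\infty=0$. ∎

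**Lemma 6.2.** *We have $\|\langle x\rangle^{-1}r_x\|_{L^2_{t,x}}+\|\langle x\rangle^{-2}r\|_{L^2_{t,x}}\lesssim\delta$.*

*Proof.* For $1\le A\le1/\delta$ let $\eta=(1+|x|/A)^{-1}$ and $\zeta=x\eta$, so that $\zeta'=\eta^2$. Put $\|r\|_A=\|\eta r_x\|_2+\|\eta'r\|_2$. Let $\mathcal X$ and $\mathcal Y$ be the $L^2(0,T)$ norms of $\|r\|_A$ and $\|r\|_{\rm loc}$, where $T\ge2$. Implicit constants in this proof do not depend on $A$ or $T$.

We use (3.1), (6.4) and the identity $\eta\eta''=2(\eta')^2$ for $x\neq0$. The jump of $\eta'$ at $0$ is $-2/A$. We obtain
$$\begin{aligned}\frac d{dt}\int\zeta\operatorname{Im}(\bar rr_x)={}&2\|(\eta r)_x\|_2^2+\|\eta'r\|_2^2-\tfrac2A|r(t,0)|^2\\&-\tfrac{p-1}{p+1}\int\eta^2|r|^{p+1}+\langle g,2\zeta r_x+\zeta'r\rangle+O(A\delta^2\nu).\end{aligned}$$
The first two terms control $\|r\|_A^2$. Since $\|\eta|r|^2\|_\infty\lesssim\|r\|_2\|r\|_A$ and $p>5$, the nonlinear term is $O(\delta^4\|r\|_A^2)$. By (6.3), (6.5) and $|\zeta|\le|x|$, the other terms are $O(\|r\|_{\rm loc}^2+\|r\|_{\rm loc}\|r\|_A)$. Hence
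$$\mathcal X\lesssim A^{1/2}\delta+\mathcal Y.\tag{6.6}$$

Next let $k=\tau(t)\chi(x/A)r$, where $\tau$ is a smooth cutoff supported in $[0,T]$, equal to $1$ on $[1,T-1]$, with $|\tau'|\lesssim1$. The commutator of $\partial_x^2$ with $\chi(x/A)$, applied to $r$, is $O(A^{-1}\|r\|_A)$ in $L^2$. By (6.1)–(6.3),
$$\|ik_t-Lk\|_2\lesssim|\tau'|\delta+(A^{-1}+C_A\delta)\|r\|_A,\qquad\|\Pi(k,\bar k)\|_2\lesssim(\delta+A^{-1})\|r\|_{\rm loc}.$$
Take the Fourier transform of $(k,\bar k)$ in $t$. Apply Lemma 6.1, using $\|\cdot\|_1\le2A^{1/2}\|\cdot\|_2$ on $[-2A,2A]$, and then Plancherel's theorem. This gives
$$\mathcal Y\lesssim A^{1/2}\delta+(A^{-1/2}+C_A\delta)\mathcal X+(\delta+A^{-1})\mathcal Y.$$
Combine this with (6.6), fix $A$ large, and then take $\delta$ small. Finally let $T\to\infty$. ∎

By (6.3) and (6.5) we deduce
$$\|\nu\|_{L^1_t}\lesssim\delta^2,\qquad\big\|e^{|x-y|/8}(|\Gamma|+|\Gamma_x|)\big\|_{L^2_{t,x}}\lesssim\delta.\tag{6.7}$$

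We next recall the identity of [PV]. Let $R_1,R_2$ satisfy equations of the type considered in (3.1), and set
$$I=\iint\operatorname{sgn}(x-x')\,(j_1\rho_2-\rho_1j_2)\,dx\,dx'.$$
Quantities with index $1$ are evaluated at $x$, and those with index $2$ at $x'$. By (3.1),
$$\dot I=4\|(R_1\bar R_2)_x\|_2^2+\iint\operatorname{sgn}(x-x')\,(\mathfrak p_1\rho_2+j_1\mathfrak m_2-\mathfrak m_1j_2-\rho_1\mathfrak p_2).\tag{6.8}$$

**Lemma 6.3.** *With $\rho=|R|^2$ we have $\|\rho_x\|_{L^2_{t,x}}\lesssim\delta^2$, $\|R\|_{L^6_tL^\infty_x}\lesssim\delta$ and $\|R(t)\|_\infty\to0$.*

*Proof.* We have $\|R\|_\infty^3\lesssim\|R\|_2\|\rho_x\|_2$, and therefore $\|W_x\rho\|_1\lesssim\delta^2\|\rho_x\|_2^2$. Take $R_1=R_2=R$ in (6.8). The terms with $W_x\rho$ are absorbed by $4\|\rho_x\|_2^2$. The terms with $\Gamma$ have time integral $O(\delta^4)$ by Lemma 6.2 and (6.7). Also $|I|\lesssim\delta^4$. This proves the two bounds.

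Since $R$ is bounded in $H^1$ and $R_t$ in $H^{-1}$, the function $\|R(t)\|_\infty$ is uniformly continuous. So it tends to $0$. ∎

As $\dot\vartheta-\omega-v^2=\alpha+v\beta$, we have proved (1) and (2) of Theorem 1.1 for $u$, with $\mathcal N\lesssim\delta$.

## §7 Scattering and end of the proof of Theorem 1.1

After a Galilean transformation we may assume $v_\infty=0$. Then $v\to0$, and $\dot y\to0$ by (6.3) and Lemma 6.3. The same lemma gives
$$R\in L^8_{t,x},\qquad W_x\in L^{4/3}_{t,x},\qquad\|W_x\|_2\|R\|_\infty\in L^1_t.\tag{7.1}$$

Fix $0<\varepsilon<1$, and $T$ such that $|v|+|\dot y|\le\varepsilon/2$ for $t\ge T$. Let $\mathcal P=1-\chi(D/\varepsilon)$. In the next three lemmas spacetime norms are taken over $t\ge T$, and constants may depend on $\varepsilon$ and $u$.

**Lemma 7.1.** *For every interval $I\subset[T,\infty)$,*
$$\Big\|\int_Ie^{-is\partial_x^2}\mathcal Pf(s)\,ds\Big\|_2\lesssim\|e^{|x-y|/8}f\|_{L^2(I\times\mathbb R)}.$$
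*Moreover $\langle x-y\rangle^{-1}\mathcal PR\in L^2_{t,x}$.*

*Proof.* For the first claim it suffices, by a $TT^*$ argument, to show that
$$e^{-|x-y(t)|/8}\,\mathcal P^2e^{i(t-s)\partial_x^2}\,e^{-|x'-y(s)|/8}$$
has norm $O(\langle t-s\rangle^{-2})$ on $L^2$. We may assume $|t-s|\ge1$. The regions where $|x-y(t)|$ or $|x'-y(s)|$ exceeds $\varepsilon|t-s|/4$ give an exponentially small contribution. Elsewhere $|x-x'|\le\varepsilon|t-s|$. Then the phase $(x-x')\xi-(t-s)\xi^2$ has derivative of size at least $|t-s||\xi|$ for $|\xi|\ge\varepsilon$. Two integrations by parts bound the kernel of $\mathcal P^2e^{i(t-s)\partial_x^2}$ by $C|t-s|^{-2}$.

For the second claim, $\mathcal PR$ is obtained from $(D-v)R$ by the multiplier $(1-\chi(\xi/\varepsilon))/(\xi-v)$. This symbol is bounded in $H^2_\xi$ uniformly in $t$, so its kernel is bounded in $L^1(\langle x\rangle dx)$. Since $|(D-v)R|=|r_x(\cdot-y)|$, Lemma 6.2 applies. ∎

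Choose $\varphi\in C_c^\infty$, supported in $[-2,-\frac12]$, with $\sum_{N\in2^{\mathbb Z}}\varphi(s/N)=1$ for $s<0$. For $\xi\in\mathcal J=[4\varepsilon,5\varepsilon]$ put
$$P_N=\varphi\big((D-\xi)/N\big),\qquad R_N=P_NR,\qquad R_+=\mathbf 1_{D>\xi}R.$$
Thus $R=R_++\sum_NR_N$. We now select a frequency $\xi$ across which the interactions are weak.

**Lemma 7.2.** *There is $\xi\in\mathcal J$ such that, for all $N$ and all $f\in L^2$ with Fourier support in $[\xi,\infty)$,*
$$\|R_N\|_{L^8_{t,x}}^4\lesssim N^{1/2}\langle\log N\rangle,\qquad\|R_N\,e^{it\partial_x^2}f\|_{L^2_{t,x}}\lesssim N^{-1/2}\langle\log N\rangle\|f\|_2.$$

*Proof.* We have $(i\partial_t+\partial_x^2+W)R_N=\Gamma_N$, where $\Gamma_N=P_N\Gamma-[P_N,W]R$. Set
$$Q_N=|R_N|+N^{-1}|(D-\xi)R_N|,\qquad\Phi_N=\iint\big(|\Gamma_N|Q_N+N^{-1}|W_x||R_N|^2+N^{-1}|R_N|^8\big)\,dx\,dt.$$
We claim that $\int_{\mathcal J}\Phi_N\,d\xi\lesssim1$ uniformly in $N$.

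The kernel of $P_N$ is $e^{i\xi h}N\check\varphi(Nh)$. Let $k_N(h)=N\langle Nh\rangle^{-10}$. Then $Q_N\lesssim k_N*|R|\lesssim\mathcal MR$. We use Plancherel's theorem in $\xi$, and the bound $|W(x-h)-W(x)|\le|h|\mathcal MW_x(x)$. Pointwise in $(t,x)$ they give
$$\int Q_N^2\,d\xi\lesssim Nk_N*\rho\lesssim N\mathcal M\rho,\qquad\int|[P_N,W]R|^2d\xi\lesssim N^{-1}(\mathcal MW_x)^2\mathcal M\rho.\tag{7.2}$$
So all terms of $\int_{\mathcal J}\Phi_N\,d\xi$, except the one containing $P_N\Gamma$, are bounded by
$$C\iint\big(\mathcal MW_x+(\mathcal MR)^6\big)\mathcal M\rho.$$
This is finite by (7.1).

The remaining term of $\Phi_N$ is at most $C\iint|\Gamma|\,k_N*Q_N$. For $N>\varepsilon$, convolution with $k_N$ is uniformly bounded on $L^2(\langle x-y\rangle^{-4}dx)$, and we use Lemma 6.2 and (6.7). For $N\le\varepsilon$ we have $P_N=P_N\mathcal P$ and $Nk_N(h)\le\langle h\rangle^{-2}$. The first bound in (7.2), applied to $\mathcal PR$, yields
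$$\int_{\mathcal J}(k_N*Q_N)^2d\xi\lesssim Nk_N*|\mathcal PR|^2\lesssim\langle x-y\rangle^2\,\|\langle\cdot-y\rangle^{-1}\mathcal PR\|_2^2.$$
Lemma 7.1 and (6.7) now prove the claim.

It follows that $\sum_N\langle\log N\rangle^{-2}\Phi_N<\infty$ for some $\xi\in\mathcal J$. We fix this $\xi$. The first estimate of the lemma is then immediate.

For the second, split $f$ into a piece with frequencies in $\xi+[0,N]$, to which we assign $N'=N$, and pieces with frequencies in $\xi+[N',2N']$ for dyadic $N'\ge N$. Consider one piece, normalized in $L^2$. Apply (6.8) to $R_1=R_N$ and to the free evolution $R_2$ of this piece, after the Galilean transformation that moves $\xi$ to $0$. Then $\mathfrak m_2=\mathfrak p_2=0$ and
$$|I|+\|j_2\|_1+\|\rho_2\|_\infty\lesssim N'.$$
Also
$$\mathfrak p_1=W_x\rho_1+2\operatorname{Re}(\bar\Gamma_N\partial_xR_1)-\partial_x\operatorname{Re}(\bar R_1\Gamma_N).$$
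In the last term we move the derivative onto $\operatorname{sgn}(x-x')$. We obtain
$$\|(R_1\bar R_2)_x\|_{L^2_{t,x}}^2\lesssim N'(1+\Phi_N).$$
The frequencies of $R_1\bar R_2$ have modulus at least $N'/2$. So $\|R_1\bar R_2\|_{L^2_{t,x}}\lesssim N'^{-1/2}\langle\log N\rangle$, and we sum over $N'$. ∎

**Lemma 7.3.** *For this $\xi$, the function $e^{-it\partial_x^2}R_+(t)$ converges in $L^2$.*

*Proof.* Since $|R|^p\lesssim|R_+|^p+\sum_N\langle\log N\rangle^{2p}|R_N|^p$, we can write
$$F(R)=F_0+\sum_NR_Ng_N,\qquad|F_0|\le C_p|R_+|^5,\qquad|g_N|\lesssim\langle\log N\rangle^{2p}|R_N|^{p-1}.$$
By duality and Lemma 7.2, for any interval $I\subset[T,\infty)$,
$$\Big\|\int_Ie^{-is\partial_x^2}\mathbf 1_{D>\xi}(R_Ng_N)\,ds\Big\|_2\lesssim N^{-1/2}\langle\log N\rangle\|g_N\|_{L^2(I\times\mathbb R)}.\tag{7.3}$$
Bernstein's inequality gives $\|R_N\|_\infty\lesssim\min(N,N^{-1})^{1/2}$. By Lemma 7.2 again, the right side of (7.3) is at most
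$$C\langle\log N\rangle^{2p+2}\min(N,N^{-1})^{\frac{p-5}2}.$$
This is summable in $N$ because $p>5$. By dominated convergence, the sum of the right sides of (7.3) for $I=[T',\infty)$ tends to $0$ as $T'\to\infty$. The term $\mathbf 1_{D>\xi}\Gamma=\mathbf 1_{D>\xi}\mathcal P\Gamma$ is treated in the same way, by Lemma 7.1 and (6.7).

The Strichartz estimate and the Christ–Kiselev lemma [CK] convert these bounds into $L^6_{t,x}$ bounds for the corresponding Duhamel integrals. On any interval $[T',t]$ we get
$$\|R_+\|_{L^6_{t,x}}\le C_p\delta+o(1)+C_p\|R_+\|_{L^6_{t,x}}^5\qquad(T'\to\infty),$$
with $C_p$ depending only on $p$. A continuity argument gives $R_+\in L^6_{t,x}$. So $F_0\in L^{6/5}_{t,x}$, and every term in the Duhamel formula for $e^{-it\partial_x^2}R_+$ converges. ∎

*Proof of (3).* By reflection, Lemma 7.3 has an analogue for negative frequencies. Since $\varepsilon$ is arbitrary, $e^{-it\partial_x^2}\mathbf 1_{|D|>\varepsilon}R$ converges in $L^2$ for every $\varepsilon>0$. The frequencies below $\varepsilon$ contribute $O(\varepsilon)$ to $\|R_x\|_2$.

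It remains to control high frequencies. For $N\ge1$ let $\mathcal A=\partial_x(1-\chi(D/N))$. Uniformly in $N$ we have $\|[\mathcal A,W]R\|_2\lesssim\|W_x\|_2\|R\|_\infty$. Since $W$ is real,
$$\Big|\frac d{dt}\|\mathcal AR\|_2^2\Big|\lesssim\|W_x\|_2\|R\|_\infty+\|\langle x-y\rangle^2\Gamma_x\|_2\,\|\langle x-y\rangle^{-2}R_x\|_2.$$
The right side is integrable and independent of $N$. So $\sup_t\|\mathcal AR(t)\|_2\to0$ as $N\to\infty$. Hence $e^{-it\partial_x^2}R_x$ converges in $L^2$. We take for $r_\infty$ the weak $H^1$ limit of $e^{-it\partial_x^2}R$. ∎

*Proof of (4).* Let $u$ be even, so that $y=v=0$. Take a smooth odd function $\varsigma$ equal to $\operatorname{sgn}x$ for $|x|\ge1$. Then $\tilde R=\varsigma R$ solves
$$i\tilde R_t+\tilde R_{xx}+W\tilde R=\tilde\Gamma:=\varsigma\Gamma+2\varsigma'R_x+\varsigma''R.$$
The source is odd, and $\|e^{|x|/8}\tilde\Gamma\|_{L^2_{t,x}}\lesssim\delta$. For odd $f$, Plancherel's theorem in $t$ gives
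$$\int_{\mathbb R}|e^{it\partial_x^2}f(x)|^2dt=c\int_0^\infty\frac{\sin^2(x\xi)}\xi|\hat f(\xi)|^2d\xi\lesssim|x|\,\|f\|_2^2.$$
By duality, $\int_0^\infty e^{-is\partial_x^2}\tilde\Gamma\,ds$ converges in $L^2$. By the Strichartz estimate and [CK], the Duhamel integral of $\tilde\Gamma$ is $O(\delta)$ in $L^4_tL^\infty_x$. On $|x|\le1$ we bound $R$ by Lemma 6.2. So on any interval $[0,t]$,
$$\|R\|_{L^4_tL^\infty_x}\lesssim\delta+\|W\tilde R\|_{L^1_tL^2_x}\lesssim\delta+\delta\|R\|^4_{L^4_tL^\infty_x}.$$
It follows that $\|R\|_{L^4_tL^\infty_x}\lesssim\delta$, and that $e^{-it\partial_x^2}\tilde R$ has a limit $f$ in $L^2$.

By Lemma 6.3, $R-\operatorname{sgn}(x)\tilde R\to0$ in $L^2$. By the asymptotics of the free flow, $\operatorname{sgn}(x)e^{it\partial_x^2}f-e^{it\partial_x^2}\operatorname{sgn}(D)f\to0$ in $L^2$. So $e^{-it\partial_x^2}R$ converges in $L^2$. Together with (3) this is (4). ∎

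*End of the proof of Theorem 1.1.* Decrease $\epsilon_0$ once more, so that §§6–7 apply with $\delta=2C_0\epsilon_0$. If $u_0\in X$, Lemma 2.3 shows that they apply to $u^\sharp$ from some time on. The finiteness in (1) and the statements (2)–(4) are preserved when we transform back to $u$.

If $u_0\in X$ is at a small distance $\epsilon$ from $g_0\in G$, a fixed symmetry reduces us to $g_0=\phi$. By Lemma 4.4(1), §§6–7 then apply from $t=0$ with $\delta=C\epsilon$. This gives the last item. ∎
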